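\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma1}{}[section]
\newenvironment{lemma}{\begin{lemma1}{\bf Lemma.}}{\end{lemma1}}
\newenvironment{theorem}{\begin{lemma1}{\bf Theorem.}}{\end{lemma1}}
\newenvironment{proposition}{\begin{lemma1}{\bf Proposition.}}{\end{lemma1}}
\newenvironment{corollary}{\begin{lemma1}{\bf Corollary.}}{\end{lemma1}}
\newenvironment{problem}{\begin{lemma1}{\bf Problem.}}{\end{lemma1}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\ddbar}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dev}{dev}
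\DeclareMathOperator{\Hom}{Hom}

\title{Log canonical cusps with bounded curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an isolated log canonical singularity which is not log terminal carries a
complete negative K\"ahler--Einstein metric of bounded curvature if and only if a punctured
neighbourhood is the quotient of a convex domain by a group of affine transformations.
\end{abstract}

\maketitle

\section{Introduction}

A log canonical surface singularity which is not log terminal is a cusp of a quotient of the
ball or of the bidisc \cite{Kob90}. In particular it carries a K\"ahler--Einstein metric which is
complete at the singular point and has bounded curvature. In arbitrary dimension Datar, Fu and Song
\cite[Thm.1.1]{DFS23} construct K\"ahler--Einstein metrics near every isolated singularity of this
kind. They also show that \emph{if} the singularity has one complete K\"ahler--Einstein metric of
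bounded geometry, then all complete ones are asymptotic to it \cite[Thm.1.4]{DFS23}. Such a model
exists for cones over abelian varieties \cite{FF18}, and more generally for the cusps defined by
Siegel domains, for instance those of Tsuchihashi \cite{Tsu83}. On the other hand, the metric given by the
Calabi ansatz on the cone over a non-flat Calabi--Yau manifold has unbounded curvature
\cite[Sec.2]{FHJ21}. This leaves the following problem.

\begin{problem} \label{problem}
Determine the isolated log canonical singularities, not log terminal, which carry a complete negative
K\"ahler--Einstein metric of bounded curvature.
\end{problem}

We solve it in every dimension. No assumption is made on the resolution of the singularity or on the
sign of the sectional curvature.

\begin{theorem} \label{theoremmain}
Let $(V,o)$ be an isolated log canonical singularity of dimension $n\geq 2$ which is not log terminal.
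The following are equivalent:
\begin{enumerate}
\item Some punctured neighbourhood of $o$ has a K\"ahler metric $\omega$, complete at $o$, with bounded
curvature and $\Ric\omega\leq-\omega$.
\item There is such a metric with $\Ric\omega=-\omega$.
\item Some finite Galois cover of $V$, \'etale outside $o$, has a log resolution $(Y,E)$ such that
$T_Y(-\log E)$ is numerically flat on the exceptional divisor $E$.
\item Some punctured neighbourhood of $o$ is biholomorphic to $\sD/\Gamma$, where $\sD\subset\C^n$ is a
convex domain containing no complex line and $\Gamma$ is a group of affine transformations acting freely and
properly discontinuously on $\sD$.
\end{enumerate}
If these conditions hold, then after a cover as in {\rm 3)} one can take
\begin{equation} \label{siegel}
\sD=\{(z,u)\in\C^r\times\C^{n-r} \ | \ \operatorname{Im} z-H(u,u)\in\sC\},
\end{equation}
where $\sC\subset\R^r$ is an open convex set and $H$ is an $r$-tuple of hermitian forms.
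\end{theorem}

When $\sC$ is a cone, \eqref{siegel} is a Siegel domain of the first or second kind. We do not assert
that $\sC$ is a cone. By a theorem of Druel and Lo Bianco \cite[Cor.1.7]{DLB22}, the flatness in 3) means
that every component of $E$ is a toric bundle over an \'etale quotient of an abelian variety and meets the
other components along its toric boundary. Bounded curvature is therefore a strong restriction as soon as
$n\geq 3$:

\begin{corollary} \label{corollarylink}
If $(V,o)$ satisfies the conditions of Theorem \ref{theoremmain}, its link is aspherical. In particular
they are never satisfied by a complete intersection of dimension at least three.
\end{corollary}

Completeness enters the proof of 1) $\Rightarrow$ 3) only through a lower bound for the volume form
(Lemma \ref{lemmavolume}). The metrics of \cite[Thm.1.1]{DFS23} satisfy this bound by construction, so their
curvature is unbounded whenever 3) fails.

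The main step is to extend the tangent bundle, after a finite cover, to a bundle on a resolution which is
numerically flat on the exceptional divisor. For bundles whose curvature is bounded by a Poincar\'e metric,
extension by growth conditions goes back to Cornalba--Griffiths, Simpson and Mochizuki
\cite{CG75,Sim88,Moc11}. We have no such bound, and use instead that the curvature is dominated by a current
without Lelong numbers. Numerical flatness then forces a dlt model to be log smooth and produces an affine
structure, which we show to be convex.

\begin{center}
{\bf Notation}
\end{center}

We refer to \cite{KM98} for singularities of pairs. Throughout, $(V,o)$ is a singularity as in Theorem
\ref{theoremmain}, $\zeta:(V,o)\to(\C^M,0)$ is an embedding, and $U$ is a punctured neighbourhood of $o$ which
we shrink freely. By Artin's theorem $(V,o)$ is algebraic, and we use an algebraic representative, smooth
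outside $o$, when necessary. A metric on $U$ is complete at $o$ if all paths tending to $o$ have infinite
length. A \emph{cover} is a finite Galois morphism from a normal germ, \'etale outside $o$. It is again log
canonical and not log terminal \cite[Prop.5.20]{KM98}.

A \emph{resolution} is a projective morphism $f:W\to V$ from a manifold which is an isomorphism over $U$,
such that $E=f^{-1}(o)=\sum_{i\in I}E_i$ is a simple normal crossing divisor. We write
$$
K_W+E\sim_\Q f^*K_V+\sum a_iE_i,
$$
so $\min a_i=0$. Every resolution is dominated by one which carries a divisor $A=\sum m_iE_i$ such that all
$m_i>0$ and $-A$ is $f$-ample. A \emph{test curve} in $E_i$ is a general complete intersection curve
$R\subset E_i$ (so $R=E_i$ if $n=2$). It satisfies $A\cdot R<0$ and $E_j\cdot R\geq 0$ for $j\neq i$.

We denote by $|s_i|$ a smooth hermitian norm of the canonical section of $\sO_W(E_i)$. A function or tensor
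defined outside $E$ has \emph{slow growth} if its norm is locally $O(\prod|s_i|^{-\varepsilon})$, equivalently
$O(|\zeta|^{-\varepsilon})$, for every $\varepsilon>0$.

\section{A structure result for resolutions}

A vector bundle $Q$ on a projective variety is numerically flat if $Q$ and $Q^*$ are nef. On a manifold such
a bundle is a successive extension of unitary flat bundles \cite[Thm.1.18]{DPS94}. By Simpson
\cite[Sec.3]{Sim92} (see also \cite[Thm.3.5]{Ou21}) it has a flat holomorphic connection of the form
$D_0+\eta$. Here $D_0$ is the unitary connection of the graded bundle, transported by a smooth splitting, and
$\eta$ is a strictly triangular $(0,1)$-form. For any connection of this form all global holomorphic sections
are parallel. Since the form is preserved by pull-backs and by $\Hom$, the connection is unique and functorial.
We call it the \emph{canonical connection}.

Let $Q$ be a vector bundle near the exceptional divisor $E$ of a resolution, numerically flat on $E$. The
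canonical connections on the $E_i$ agree on the intersections. They define a local system on $E$, hence on a
neighbourhood of $E$, which we denote by $\LL(Q)$. Since $E$ is connected, a section of $Q|_E$ is determined by
its value at one point.

\begin{lemma} \label{lemmaflat}
In this situation the following holds near $E$:
\begin{enumerate}
\item $R^qf_*(K_W\otimes Q)=0$ for $q>0$.
\item A meromorphic section of $Q$ with poles in $E$ is holomorphic.
\item If all $a_i$ are integers, there is an isomorphism $Q\to\LL(Q)\otimes\sO_W$ which is the identity on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $\xi$ be the tautological class on $\mathbb{P}(Q)$. The class $(\operatorname{rk}Q+1)\xi-\det Q$ is nef
and big over $V$, and its sum with $K_{\mathbb{P}(Q)}$ is $K_W+\xi$. Apply the relative Kawamata--Viehweg theorem
\cite[Thm.3.7]{Nak87}.

2) We may suppose that the divisor $A$ exists. Let $\sum b_jE_j\neq 0$ be the polar divisor, and choose $i$ such
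that $b_i/m_i$ is maximal. For a test curve $R\subset E_i$ we have
$\sum b_jE_j\cdot R\leq (b_i/m_i)A\cdot R<0$. Thus $Q(\sum b_jE_j)|_R$ has no non-zero section, a contradiction.

3) Set $Q'=\Hom(Q,\LL(Q)\otimes\sO_W)$, $E^0=\sum_{a_i=0}E_i\neq 0$ and $B=\sum_{a_i>0}(a_i-1)E_i$. Since
$K_W\equiv_f B-E^0$, we have $R^1f_*Q'(B-E^0)=0$ by 1). Hence the identity on $E^0$ lifts to a section of $Q'(B)$.
By 2) it is a section of $Q'$. It is the identity on $E^0$, so on all of $E$.
\end{proof}

\begin{proposition} \label{propositionconvex}
Let $(Y,E)$ be a resolution of $(V,o)$ such that $T_Y(-\log E)$ is numerically flat on $E$.
\begin{enumerate}
\item The point $o$ has a basis of punctured neighbourhoods $\sD_c/\Gamma$, $0<c\leq c_0$, where the $\sD_c$ are
nested convex domains of the form \eqref{siegel} without complex lines, and $\Gamma$ is a group of affine
transformations acting freely and properly discontinuously.
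\item If a finite group $G$ acts on $(V,o)$, then some $G$-invariant punctured neighbourhood is covered by a convex
domain without complex lines, on which all lifts of elements of $G$ are affine.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $T=T_Y(-\log E)$, $\LL=\LL(T)$ and $\sV=\LL\otimes\sO_Y$. Since $K_Y+E$ is numerically trivial on $E$, all $a_i$
are zero. The logarithmic tangent bundle of $(E_i,(E-E_i)|_{E_i})$ is $T|_{E_i}/\sO_{E_i}$, so it is numerically
flat. By \cite[Cor.1.7]{DLB22} this pair is a locally trivial bundle over an \'etale quotient $S_i$ of an abelian
variety, and its fibre is a toric manifold with its boundary. A stratum $Z$ of $E$ is called minimal if it contains
no other stratum. The minimal strata in $E_i$ are \'etale over $S_i$.

{\bf Step 1: An affine structure on $U$.}
By Lemma \ref{lemmaflat} there is an isomorphism $\theta_0:T\to\sV$ which is the identity on $E$. We view it as a
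logarithmic one-form with values in $\LL$, and claim that $d\theta_0$ vanishes on $E$ as a section of
$\Omega^2_Y(\log E)\otimes\sV$.

Let $Z$ be a minimal stratum, say a component of $E_1\cap\dots\cap E_r$. It has an \'etale cover $\C^{n-r}/\Lambda$.
The bracket of $T$ descends to $T|_Z$ and identifies it with the sheaf of invariant vector fields on the
$(\C^*)^r$-bundle given by the $\sO_Z(E_j)$. By the Appell--Humbert theorem the universal cover of this bundle has
coordinates $(z,u)\in\C^r\times\C^{n-r}$, with $e^{z_j}$ the fibre coordinates, in which a finite index subgroup of the
deck group is a lattice in the real unipotent group $\sN$ of all maps
$$
(z,u)\mapsto\Bigl(z+\pi H(u,\lambda)+\frac{\pi}{2}H(\lambda,\lambda)+ix,\ u+\lambda\Bigr),
\qquad \lambda\in\C^{n-r},\ x\in\R^r .
$$
Here $H$ is an $r$-tuple of hermitian forms, linear in the first variable. Consider the connection for which the
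$\partial_{z_j}$ and $\partial_{u_k}$ are parallel. The fields $\partial_{z_j}$ and
$\partial_{u_k}+\pi H(\partial_{u_k},u)\cdot\partial_z$ form a smooth frame over $\C^{n-r}/\Lambda$, and in this frame the
connection is $d+\eta$ with $\eta$ a strictly triangular $(0,1)$-form. So it is the canonical connection. Its parallel
sections commute, hence $d\theta_0|_Z=0$. Since $\Omega^2_Y(\log E)\otimes\sV$ is numerically flat on $E$, the claim
follows.

The complex $\Omega_Y^\bullet(\log E)(-E)\otimes\sV$ is a resolution of $j_!\LL$, where $j:U\to Y$ is the inclusion.
Each of its terms is the tensor product of $K_Y$ and a bundle which is numerically flat on $E$, so it has no higher
direct images on $V$. Thus the complex of germs of sections along $E$ computes $H^*(E,(j_!\LL)|_E)=0$. We get
$d\theta_0=d\theta_1$ for a section $\theta_1$ of $\Omega_Y^1(\log E)(-E)\otimes\sV$. Then $\theta=\theta_0-\theta_1$ is a
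closed form, and it is an isomorphism $T\to\sV$ which is the identity on $E$. Its local primitives define an affine
structure on $U$. We denote the developing map by $\dev$.

In the situation of 2), choose a $G$-equivariant resolution dominating $Y$. By Lemma \ref{lemmaflat},2) the action of
$G$ on $T_U$ extends to the pull-back of $T$, hence to $\LL$. The average of the translates of $\theta$ is still closed
and the identity on the exceptional divisor. So we can suppose that $G$ preserves the affine structure.

{\bf Step 2: A foliation by $\sN$-orbits.}
On the universal cover of a tubular neighbourhood $\sU_Z$ of $Z$ the closed form $\theta$ can be written as
$(d\log y_1,\dots,d\log y_r,du)$, where $y_j$ is an equation of $E_j$. We can normalise so that $y_j$ and $u$ induce
the coordinates $e^{z_j}$ and $u$ of Step 1. Deck transformations act on $(\log y,u)$ by affine maps, and these maps
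are determined by their effect along $Z$. Hence a finite index subgroup of the holonomy of $\sU_Z\setminus E$ is a lattice
in $\sN$.

Let $\sU_i$ be a tubular neighbourhood of a component $E_i\supset Z$. Up to homotopy, $\sU_i\setminus E$ is an
$(S^1)^r$-bundle over $S_i$ and $\sU_Z\setminus E$ is its pull-back to $Z$. So $\pi_1(\sU_Z\setminus E)$ has finite index
in $\pi_1(\sU_i\setminus E)$, and $\sN$ is the identity component of the real Zariski closure of the holonomy of
$\sU_i\setminus E$. Its Lie algebra defines a locally constant sheaf of real affine vector fields on $\sU_i\setminus E$,
independent of $Z$. Every component of $E_i\cap E_j$ contains a minimal stratum, so these sheaves glue on $U$. They define
a foliation whose leaves develop into the $\sN$-orbits, which are the fibres of
$$
t:\C^n\to\R^r,\qquad t(z,u)=\frac{\pi}{2}H(u,u)-\operatorname{Re}z .
$$

We claim that for every $\delta>0$ the leaves passing sufficiently close to $o$ are compact and contained in
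$\{|\zeta|<\delta\}$. After a finite \'etale cover of $\sU_i$ its holonomy lies in $\sN$, so $t\circ\dev$ is single-valued.
Let $e_j\in\Z^r=\pi_1((S^1)^r)$ be the class of a small loop around $E_j$; it is the residue of $\theta$. In a chart where
the $E_j$ have equations $y_j$, with $|y_j|<1$, we have
$$
t\circ\dev=-\sum_j(\log|y_j|)\,e_j+O(1).
$$
In particular $|t\circ\dev|\to\infty$ along $E$. Modulo $e_i$, the $e_j$ occurring in these charts generate the cones of the
complete fan of the toric fibre. So there is a continuous piecewise linear function $\psi$ on $\R^r$ such that
$\psi(\sum c_je_j)=c_i$ over each of these cones. We get $\log|s_i|=-\psi(t\circ\dev)+O(1)$. Thus $\log|s_i|$ has uniformly
bounded oscillation along the leaves near $E_i$, and no leaf accumulates at $E$. This proves the claim.

{\bf Step 3: A convex function.}
Let $U_1$ be a connected punctured neighbourhood of $o$ which is a union of compact leaves as in Step 2, and let
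$\tilde U_1$ be its universal cover. A finite cover of a leaf has holonomy in $\sN$, so it inherits a complete metric from an
invariant metric on the orbit. Hence $\dev$ maps every leaf of $\tilde U_1$ isomorphically onto an orbit, and the action of
$\sN$ lifts to $\tilde U_1$. Some lattice $\sN_0\subset\sN$ acts by deck transformations on one leaf, hence everywhere. Set
$$
p(x)=\int_{\sN_0\backslash\sN}|\zeta(gx)|^2\,dg ,
$$
where $dg$ is the invariant probability measure. This is the mean of $|\zeta|^2$ over the leaf through $x$, so it descends to
$U_1$. It is smooth and strictly plurisubharmonic, and $\log p$ is plurisubharmonic. By Step 2 the sets $\{p<c\}$ form a basis
of punctured neighbourhoods, and there is a $c_0>0$ such that $\{c\leq p\leq c_0\}$ is compact for all $c>0$.

Locally $p=F\circ t$. At a point with $u=0$ the Levi form and the real affine Hessian of $p$ are
$$
\tfrac14F''(dz,d\bar z)+\tfrac{\pi}{2}\,dF(H(du,du)),\qquad
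F''(\operatorname{Re}dz,\operatorname{Re}dz)+\pi\,dF(H(du,du)).
$$
Every point can be moved to $\{u=0\}$ by $\sN$. So $p$ is convex for the affine structure, and the kernel of its Hessian is
tangent to the translations $i\R^r\subset\sN$. For the same reason $\log p$ is convex.

{\bf Step 4: Convexity of the universal cover.}
We adapt an argument from the theory of Hessian manifolds, cf.\ \cite{SY97}. We claim that an affine geodesic
$\gamma:[0,s_0)\to\tilde U_1$ with $s_0<\infty$ and $p\circ\gamma\leq c_0$ extends beyond $s_0$. The convex function
$\log p\circ\gamma$ is bounded below, so $\gamma$ stays over a compact subset of $U_1$. The translations $i\R^r$ act on
$\tilde U_1$, so by compactness there is a $\delta>0$ with the following property: over this subset, every tangent vector $v$
with $\operatorname{Hess}p(v,v)\leq\delta$ generates a geodesic defined on $[0,2]$. If $\gamma$ does not extend, we obtain
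$(p\circ\gamma)''(s)\geq\delta(s_0-s)^{-2}$. Integrating twice gives $p\circ\gamma\to\infty$, a contradiction.

Let $U_0$ be the component of $\{p<c_0\}$ adjacent to $o$, and let $\sD$ be a component of its preimage in $\tilde U_1$.
Fix $x\in\sD$. The set of points joined to $x$ by a geodesic in $\sD$ is open. It is also closed, by the claim and because
$p$ is bounded on a geodesic by its values at the ends. Hence any two points of $\sD$ are joined by a geodesic, and $\dev$
identifies $\sD$ with a convex domain. Thus $U_0=\sD/\Gamma$ with $\Gamma$ affine. Since $\zeta$ is bounded, $\sD$ contains no
complex line by Liouville's theorem.

The domains $\sD_c=\sD\cap\{p<c\}$ are convex and $\sN$-invariant. Intersecting with $\{u=0\}$ we see that
$\sD_c=t^{-1}(\sC)$ with $\sC$ convex. After multiplying $z$ and $H$ by constants, this is \eqref{siegel}, which proves 1).

For 2), take $c_0$ so small that $p_G=\sum_{g\in G}g^*p$ is defined on $U_0$. For $c\ll c_0$ the set $\{p_G<c\}$ is a
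$G$-invariant punctured neighbourhood contained in $U_0$. Since $G$ is affine, $p_G$ is convex, so the preimage of this set in
$\sD$ is convex.
\end{proof}

\section{An extension result for the tangent bundle}

In this section $\omega$ is a metric as in Theorem \ref{theoremmain},1), the bundle $T=T_U$ has the induced norm, and $W$ is a
resolution with a divisor $A$ as in the Notation. Let $\mu=|\sigma|^{2/d}$ be the volume form defined by a generator $\sigma$
of $\sO_V(dK_V)$, and set
$$
\varphi=\log(\omega^n/\mu),\qquad\text{so that}\qquad \ddbar\varphi=-\Ric\omega\geq\omega .
$$
Since $V$ is normal and $n\geq 2$, the function $\varphi$ extends to a plurisubharmonic function near $o$. We normalise $\sigma$
so that $\varphi\leq 0$. As the curvature is bounded, there is a $b>0$ such that:
\begin{itemize}
\item the metric $|\cdot|^2e^{-b\varphi}$ on $T$ is Nakano semipositive;
\item $\log|v|^2+b\varphi$ is plurisubharmonic for every local holomorphic section $v$ of $T$.
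\end{itemize}
The following estimate is a variant of Yau's Schwarz lemma; compare \cite[Thm.1.1, Thm.1.3]{DFS23}.

\begin{lemma} \label{lemmavolume}
The function $e^{-\varphi}$ has slow growth.
\end{lemma}

\begin{proof}
Choose the norms so that $|s_i|<1/e$ and $\sum m_i\,\ddbar\log|s_i|^2$ extends to a K\"ahler form near $E$. For
$0<\delta\ll\varepsilon$ set
$$
\chi=\varepsilon\sum m_i\log|s_i|^2-\delta\sum\log(-\log|s_i|^2).
$$
Then $\ddbar\chi$ is a metric of Poincar\'e type. If $dV$ is a smooth volume form on $W$, then $\mu$ is comparable to
$\prod|s_i|^{2a_i-2}dV$ with $a_i\geq 0$, so
$$
(\ddbar\chi)^n\geq\frac{c\,dV}{\prod|s_i|^2(\log|s_i|^2)^2}\geq c'e^{\chi}\mu .
$$
Set $h=e^{(\chi-\varphi)/n}$. The scalar curvature is bounded, so the arithmetic-geometric inequality gives
$\Delta_\omega\log h\geq c''h-C$. By completeness the unit ball around a point $x$ close to $o$ is relatively compact in $U$.
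Apply the maximum principle and the Laplacian comparison theorem to $(1-\operatorname{dist}(x,\cdot)^2)^2h$, as in \cite{CY75}.
We obtain a bound for $h(x)$ which does not depend on $x$. Thus $\varphi\geq\chi-C_\varepsilon$.
\end{proof}

\begin{lemma} \label{lemmaframe}
Let $z_1,\dots,z_n$ be coordinates centred at a point of $E$ such that $E=\{z_1\cdots z_k=0\}$. Near this point:
\begin{enumerate}
\item There are a holomorphic frame $v_1,\dots,v_n$ of $T$ outside $E$ and vectors $\alpha_l\in[0,1)^k$ such that the frame
$(|z|^{-\alpha_l}v_l)_l$ and its dual frame have slow growth.
\item The sections of $T_W(-\log E)$ have slow growth.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1: An approximate frame.}
Set $a_i=1$ for $i>k$, and let $N>n^2$ be an integer with $Na_i\in\Z$ for all $i$. Consider the map
$q(w)=(w_1^N,\dots,w_n^N)$ on the unit polydisc $\Delta$. Write $\mathbf{w}=w_1\cdots w_n$ and
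$\Delta^*=\Delta\setminus\{\mathbf{w}=0\}$. The section
$$
\tau=\prod w_i^{N(1-a_i)}\;q^*(\partial_{z_1}\wedge\dots\wedge\partial_{z_n})
$$
of $q^*\det T$ has $|\tau|^2$ comparable to $e^\varphi$. We consider the holomorphic sections $s$ of $q^*T$ on $\Delta^*$ with
$\|s\|^2=\int|s|^2e^{-b\varphi}<\infty$, for the Lebesgue measure in $w$. The function $|s|^2e^{b\varphi}$ is plurisubharmonic
and its integral is at most $\|s\|^2$. The mean value inequality on polydiscs of radii $|w_i|/2$ gives
\begin{equation} \label{mean}
|s|^2e^{b\varphi}\leq C\|s\|^2|\mathbf{w}|^{-2}\qquad\text{on }\tfrac12\Delta^* .
\end{equation}
For $n$ such sections $s^1,\dots,s^n$ set $g=\mathbf{w}^n\,(s^1\wedge\dots\wedge s^n)/\tau$. Then
$|g|^2\leq Ce^{-(nb+1)\varphi}\prod\|s^l\|^2$, which is integrable by Lemma \ref{lemmavolume}. Hence $g$ is holomorphic on
$\frac12\Delta$, and $|g|\leq C\prod\|s^l\|$ on $\frac14\Delta$.

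Let $x=(\rho,\dots,\rho)$. By the Ohsawa--Takegoshi theorem for Nakano semipositive bundles \cite{Ohs88}, we can choose the
$s^l$ orthonormal at $x$ with $\|s^l\|^2\leq Ce^{-b\varphi(x)}$, where $C$ does not depend on $x$. Then
$|g(x)|\geq c\rho^{n^2}$. If $g$ had multiplicity $>n^2$ at the origin, we would get $1\leq C\rho\,e^{-nb\varphi(x)/2}$. For small
$\rho$ this contradicts Lemma \ref{lemmavolume}.

So for some choice of the $s^l$ the multiplicity of $g$ is at most $n^2$. By multilinearity we can suppose that the $s^l$ are
eigenvectors for the Galois group of $q$, that is $s^l=w^{c_l}q^*v_l$. Then $g=w^\gamma g_0(z)$ with $0\leq\gamma_i<N$ and $g_0$
holomorphic. Since $N>n^2$, we have $g_0(0)\neq 0$ and $\gamma_i\leq n^2$. Thus the $v_l$ form a frame near the origin, outside the
coordinate hyperplanes, and this frame and its dual have polynomial growth.

{\bf Step 2: The frame is exact for large $N$.}
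For a germ $v\neq0$ of polynomial growth, let $\ord_iv$ be the supremum of the $a\in\R$ such that $|v|=O(|z_i|^a)$ near general
points of $\{z_i=0\}$. For $M\gg0$ the function $\log|v|+b\varphi/2+M\log|z_1\cdots z_n|$ is plurisubharmonic across the hyperplanes.
By Lemma \ref{lemmavolume} its generic Lelong numbers along them are the $\ord_iv+M$. By Siu's decomposition theorem,
\begin{equation} \label{order}
|v|\leq Ce^{-b\varphi/2}\prod|z_i|^{\ord_iv}.
\end{equation}
By Step 1 the germs of polynomial growth are combinations of $n$ of them with meromorphic coefficients. Germs whose orders are
distinct modulo $\Z$ are linearly independent over the meromorphic functions, so $\ord_i$ takes at most $n$ values modulo $\Z$.
Moreover $\ord_i(v_1\wedge\dots\wedge v_n)\in a_i+\Z$. Hence
$$
d_i=\ord_i(v_1\wedge\dots\wedge v_n)-\sum_l\ord_iv_l\geq 0
$$
lies in a finite union of cosets of $\Z$ which does not depend on $N$. By \eqref{mean} we have $N\ord_iv_l+c_{l,i}\geq-1$, while
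$N\ord_i(v_1\wedge\dots\wedge v_n)+\sum_lc_{l,i}=\gamma_i-n$. So $d_i\leq n^2/N$, and $d_i=0$ if $N$ is large.

Multiplying the $v_l$ by monomials we can suppose that $\alpha_{l,i}=\ord_iv_l$ lies in $[0,1)$. For $i>k$ these orders are
integers, so they vanish, and the $v_l$ form a holomorphic frame outside $E$. By \eqref{order} the $|z|^{-\alpha_l}v_l$ have slow
growth. Since all $d_i$ vanish, the norm of their wedge product is comparable to $e^{\varphi/2}$. So the dual frame has slow growth too.

{\bf Step 3: Proof of Statement 2).}
Let now $q$ ramify only in the first $k$ variables. We have $q^*\omega\leq\ddbar(\varphi\circ q)$, so $q^*\omega$ has locally finite
mass. Thus the sections $s=dq(\partial_{w_j})$ of $q^*T$ are square integrable. As in \eqref{mean} we get
$|s|^2e^{b\varphi}\leq C|w_1\cdots w_k|^{-2}$. So the fields $z_j\partial_{z_j}$ for $j\leq k$ and $\partial_{z_j}$ for $j>k$ have orders
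at least $-1/N$ for all $N$. Conclude by \eqref{order}.
\end{proof}

The numbers $\alpha_{l,i}$ represent the values of $\ord_i$ modulo $\Z$, so their set depends only on $E_i$. We call them the
\emph{weights} along $E_i$. For $c\in\R^I$ let $P_c(T^{\otimes m})$ be the sheaf on $W$ of sections $v$ of $T^{\otimes m}$ such that
$\prod|s_i|^{-c_i}v$ has slow growth. By Lemma \ref{lemmaframe} it is locally free: a frame is given by the tensor products of the
$v_l$, multiplied by suitable monomials. Since $\partial_{z_1}\wedge\dots\wedge\partial_{z_n}$ has order $a_i-1$ along $E_i$, we have
\begin{equation} \label{det}
\det P_0(T)+\sum_i\Bigl(\sum_l\alpha_{l,i}\Bigr)E_i=-(K_W+E)+\sum a_iE_i\equiv_f 0 .
\end{equation}

\begin{proposition} \label{propositionextension}
After replacing $V$ by a cover, on every sufficiently high resolution $W$ the bundle $T$ extends to a vector bundle $P$ which is
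numerically flat on $E$. There is an inclusion $T_W(-\log E)\subset P$ whose determinant has divisor $\sum a_iE_i$. In particular
the $a_i$ are integers.
\end{proposition}

\begin{proof}
{\bf Step 1: There is a line bundle $L$ such that $P_c(T^{\otimes m})\otimes L$ is globally generated near $E$ for all $m\geq 1$ and
$c\in[0,1]^I$.}

If $\delta>0$ is small with respect to $c$ and $m$, the sections of $P_c(T^{\otimes m})$ are exactly those which are locally square
integrable on $W$ for the metric
$$
|\cdot|^2e^{-mb\varphi}\prod|s_i|^{-2(c_i+1-\delta)} .
$$
Outside $E$, the curvature of this metric is bounded below in the sense of Nakano by a smooth form on $W$ which is independent of
$m$, $c$ and $\delta$. Take $V$ to be a small Stein neighbourhood, so that $W\setminus E$ has a complete K\"ahler metric. Let $L_0$ be
a sufficiently positive $f$-very ample line bundle. As in the proof of Nadel's theorem, the $L^2$-estimates \cite{Dem82}, applied
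locally and globally outside $E$, give
$$
H^q(W,K_W\otimes P_c(T^{\otimes m})\otimes L_0^{j})=0\qquad\text{for all } q,j\geq 1 .
$$
By Castelnuovo--Mumford regularity we can take $L=K_W\otimes L_0^{n+1}$.

{\bf Step 2: The weights are rational.}
Let $\alpha$ be a weight along $E_i$ and $R\subset E_i$ a test curve. Let $\epsilon_i\in\R^I$ be the $i$-th basis vector. For small
$\delta>0$ the sheaf
$$
G_\alpha=\bigl(P_{\alpha\epsilon_i}(T)/P_{(\alpha+\delta)\epsilon_i}(T)\bigr)|_R
$$
is a vector bundle, say of rank $g$. Local frames are given by the $v_l$ with $\alpha_{l,i}=\alpha$. Set
$$
d(\alpha)=\deg G_\alpha+g\,\alpha\,E_i\cdot R+\sum_{j\neq i}\ \sum_{x\in R\cap E_j}\ \sum_{\alpha_{l,i}=\alpha}\alpha_{l,j},
$$
where the last sum refers to the frame at $x$.

Take the $m$-th tensor power of the wedge product of these $v_l$, and divide it by the monomial which brings its orders into $[0,1)$.
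The resulting local sections generate a line bundle on $R$ of degree $m\,d(\alpha)+O(1)$. It is contained in
$$
\bigl(P_{\beta\epsilon_i}(T^{\otimes gm})/P_{(\beta+\delta)\epsilon_i}(T^{\otimes gm})\bigr)|_R ,
$$
where $\beta$ is the fractional part of $gm\alpha$. This bundle is the direct sum of its pieces indexed by the weights along $E_i$ of the
$gm$ factors, and our line bundle is split off from the piece $(\alpha,\dots,\alpha)$ by antisymmetrisation. So it is a quotient of
$P_{\beta\epsilon_i}(T^{\otimes gm})|_R$, and by Step 1 its degree is at least $-L\cdot R$. Hence $d(\alpha)\geq 0$. The $G_\alpha$ are the graded
pieces of a filtration of $P_0(T)|_R$, so $\sum_\alpha d(\alpha)=0$ by \eqref{det}. Thus $d(\alpha)=0$ for all $\alpha$.

Suppose that some weight is irrational. Choose a $\Q$-linear map $\ell:\R\to\R$ which vanishes on $\Q$ and is positive on this weight. Choose
$i$ and a weight $\alpha$ along $E_i$ such that $M=\ell(\alpha)/m_i>0$ is maximal. Then
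$$
0=\ell(d(\alpha))\leq gM\sum_jm_jE_j\cdot R=gM\,A\cdot R<0,
$$
a contradiction.

{\bf Step 3: Removing the weights.}
By Kawamata's covering lemma \cite[Thm.1-1-1]{KMM87}, applied to a compactification of $W$, there is a finite Galois morphism
$\kappa:W'\to W$ such that $W'$ is smooth, $E'=\kappa^{-1}(E)$ has simple normal crossings, and the ramification indices over $E$ clear the
denominators of all weights. The frames $z^{-\alpha_l}v_l$ are single-valued locally on $W'$. They extend $\kappa^*T$ to an equivariant vector
bundle $P'$, the sheaf of sections of slow growth. The argument of Step 1 applies on $W'$ and shows that a fixed twist of $P'^{\otimes m}$ is
globally generated for all $m$. So $P'$ is nef on $E'$, and it is numerically flat by \eqref{det}.

The local system $\LL(P')$ is equivariant. Suppose that an element of the Galois group fixes $x\in E'$ and points outside $E'$ arbitrarily close
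to $x$. It acts trivially on the fibres of $\kappa^*T$ at these points, hence on $P'_x$, hence on $\LL(P')$ near $x$. Therefore $\LL(P')$
descends to a local system on $U$. In a chart as in Lemma \ref{lemmaframe}, a loop $\gamma\in\Z^k$ around $E$ acts through the stabiliser of a
point of $E'$. So its monodromy is diagonalisable with eigenvalues $\exp(\pm2\pi i\langle\alpha_l,\gamma\rangle)$, and it has finite order.

The local fundamental group of $(V,o)$ is finitely generated. By Selberg's lemma it has a normal subgroup of finite index whose monodromy is
torsion-free. Replace $V$ by the corresponding cover. Then the frames $z^{-\alpha_l}v_l$ are single-valued locally on every resolution dominating
the original one. They and their duals have slow growth, so all weights are now zero. Thus $P=P_0(T)$ satisfies
$P^{\otimes m}=P_0(T^{\otimes m})$, and it is numerically flat by Step 1 and \eqref{det}. The last statements follow from
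Lemma \ref{lemmaframe},2) and the computation of orders leading to \eqref{det}.
\end{proof}

\section{Proofs of the main statements}

\begin{proof}[Proof of Theorem \ref{theoremmain}.]
1) $\Rightarrow$ 3). We replace $V$ by the cover of Proposition \ref{propositionextension}.

We first choose a crepant dlt model $(Y,E_Y)\to V$ whose fibre over $o$ is the reduced exceptional divisor $E_Y$. Start with any $\Q$-factorial
dlt modification $(Y_0,E_{Y_0})$ \cite[Thm.3.1]{KK10}, and let $Y_1$ be a minimal model over $V$ of the klt variety $Y_0$ \cite{BCHM10}. The
pair $(Y_1,E_{Y_1})$ is crepant over $V$, so $-E_{Y_1}$ is nef over $V$. It is not zero since $V$ is not klt. Hence the fibre over $o$ is the
support of $E_{Y_1}$ \cite[Lemma 3.39]{KM98}. As this divisor is $\Q$-Cartier, we can take for $Y$ a dlt modification of $(Y_1,E_{Y_1})$. The
morphism $Y\to V$ has no exceptional divisor over the manifold $U$, so it is an isomorphism over $U$.

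Let $W$ and $P$ be as in Proposition \ref{propositionextension}, with $W$ dominating $Y$. By Lemma \ref{lemmaflat} we have
$P\simeq\LL(P)\otimes\sO_W$. A resolution of a klt space induces an isomorphism of fundamental groups \cite[Thm.1.1]{Tak03}, so $\LL(P)$ descends
to $Y$. Thus $P$ is the pull-back of a vector bundle $P_Y$ (compare the descent theorem of \cite{GKPT19}). The components of $E_Y$ have $a_i=0$, so
$P_Y$ and the reflexive sheaf $T_Y(-\log E_Y)$ agree in codimension one. Hence they are equal, and $T_Y(-\log E_Y)$ is locally free and numerically
flat on $E_Y$.

It remains to see that the locus $\Sigma\subset E_Y$ where $(Y,E_Y)$ is not log smooth is empty. We argue as in the known cases of the
Lipman--Zariski conjecture, cf.\ \cite[Sec.6]{GKKP11}. The flows of sections of $T_Y(-\log E_Y)$ preserve $E_Y$ and $\Sigma$. By functorial
resolution and principalisation \cite[Ch.3]{Kol07}, they lift to a log resolution $Y'\to Y$ on which the preimage of $\Sigma$ is a divisor. The
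lifted vector fields are tangent to the reduced preimage $E'$ of $E_Y$. Taking the wedge product of a local frame, we see that a generator of
$\sO_Y(-K_Y-E_Y)$ lifts to a holomorphic section of $\sO_{Y'}(-K_{Y'}-E')$. So no component of $E'$ has positive log discrepancy. Since the pair is
dlt, every divisor with centre in $\Sigma$ has positive log discrepancy. Thus $\Sigma=\emptyset$.

3) $\Rightarrow$ 4). Apply Proposition \ref{propositionconvex},2) to the cover and its Galois group, which acts freely outside the singular point.
The last statement of the theorem is Proposition \ref{propositionconvex},1).

4) $\Rightarrow$ 2). A convex domain without complex lines is biholomorphic to a bounded domain with the uniform squeezing property \cite{NA17}. On
such a domain there is a complete K\"ahler--Einstein metric with $\Ric\omega=-\omega$, and it has bounded curvature \cite{Yeu09}. It is unique by
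Yau's Schwarz lemma, so it descends to a complete metric on $\sD/\Gamma$.

2) $\Rightarrow$ 1) is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollarylink}.]
Asphericity is invariant under finite coverings, so we can suppose that Proposition \ref{propositionconvex} applies. The neighbourhoods $\sD_c/\Gamma$
are aspherical and form a basis. A conical punctured neighbourhood thus contains one of them, which in turn contains a smaller conical one. Hence the
identity of the link factors up to homotopy through an aspherical space, and the link is aspherical. The link of an isolated complete intersection
singularity of dimension at least three is simply connected \cite{Ham71}. Being a closed manifold of positive dimension, it is not aspherical.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan.
\newblock Existence of minimal models for varieties of log general type.
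\newblock {\em J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem[CG75]{CG75}
M.~Cornalba and P.~Griffiths.
\newblock Analytic cycles and vector bundles on non-compact algebraic varieties.
\newblock {\em Invent. Math.}, 28:1--106, 1975.

\bibitem[CY75]{CY75}
S.-Y. Cheng and S.-T. Yau.
\newblock Differential equations on {R}iemannian manifolds and their geometric applications.
\newblock {\em Comm. Pure Appl. Math.}, 28:333--354, 1975.

\bibitem[Dem82]{Dem82}
J.-P. Demailly.
\newblock Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif
au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 15:457--511, 1982.

\bibitem[DFS23]{DFS23}
V.~Datar, X.~Fu, and J.~Song.
\newblock K\"ahler--{E}instein metrics near an isolated log-canonical singularity.
\newblock {\em J. Reine Angew. Math.}, 797, 2023. arXiv:2106.05486.

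\bibitem[DLB22]{DLB22}
S.~Druel and F.~Lo~Bianco.
\newblock Numerical characterization of some toric fiber bundles.
\newblock {\em Math. Z.}, 300, 2022. arXiv:2003.13818.

\bibitem[DPS94]{DPS94}
J.-P. Demailly, T.~Peternell, and M.~Schneider.
\newblock Compact complex manifolds with numerically effective tangent bundles.
\newblock {\em J. Algebraic Geom.}, 3:295--345, 1994.

\bibitem[FF18]{FF18}
H.~Fang and X.~Fu.
\newblock On the construction of a complete {K}\"ahler--{E}instein metric with negative scalar curvature near an
isolated log-canonical singularity.
\newblock arXiv:1810.05194, 2018.

\bibitem[FHJ21]{FHJ21}
X.~Fu, H.-J. Hein, and X.~Jiang.
\newblock Asymptotics of {K}\"ahler--{E}instein metrics on complex hyperbolic cusps.
\newblock arXiv:2108.13390, 2021.

\bibitem[GKKP11]{GKKP11}
D.~Greb, S.~Kebekus, S.~Kov\'acs, and T.~Peternell.
\newblock Differential forms on log canonical spaces.
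\newblock {\em Publ. Math. IH\'ES}, 114:87--169, 2011.

\bibitem[GKPT19]{GKPT19}
D.~Greb, S.~Kebekus, T.~Peternell, and B.~Taji.
\newblock Nonabelian {H}odge theory for klt spaces and descent theorems for vector bundles.
\newblock {\em Compos. Math.}, 155:289--323, 2019.

\bibitem[Ham71]{Ham71}
H.~Hamm.
\newblock Lokale topologische {E}igenschaften komplexer {R}\"aume.
\newblock {\em Math. Ann.}, 191:235--252, 1971.

\bibitem[KK10]{KK10}
J.~Koll\'ar and S.~Kov\'acs.
\newblock Log canonical singularities are {D}u {B}ois.
\newblock {\em J. Amer. Math. Soc.}, 23:791--813, 2010.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori.
\newblock {\em Birational geometry of algebraic varieties}.
\newblock Cambridge University Press, 1998.

\bibitem[KMM87]{KMM87}
Y.~Kawamata, K.~Matsuda, and K.~Matsuki.
\newblock Introduction to the minimal model problem.
\newblock {\em Adv. Stud. Pure Math.}, 10:283--360, 1987.

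\bibitem[Kob90]{Kob90}
R.~Kobayashi.
\newblock Uniformization of complex surfaces.
\newblock {\em Adv. Stud. Pure Math.}, 18-II:313--394, 1990.

\bibitem[Kol07]{Kol07}
J.~Koll\'ar.
\newblock {\em Lectures on resolution of singularities}.
\newblock Princeton University Press, 2007.

\bibitem[Moc11]{Moc11}
T.~Mochizuki.
\newblock Wild harmonic bundles and wild pure twistor $D$-modules.
\newblock {\em Ast\'erisque}, 340, 2011.

\bibitem[NA17]{NA17}
N.~Nikolov and L.~Andreev.
\newblock Boundary behavior of the squeezing functions of $\C$-convex domains and plane domains.
\newblock {\em Internat. J. Math.}, 28, 2017.

\bibitem[Nak87]{Nak87}
N.~Nakayama.
\newblock The lower semi-continuity of the plurigenera of complex varieties.
\newblock {\em Adv. Stud. Pure Math.}, 10:551--590, 1987.

\bibitem[Ohs88]{Ohs88}
T.~Ohsawa.
\newblock On the extension of $L^2$ holomorphic functions. {II}.
\newblock {\em Publ. Res. Inst. Math. Sci.}, 24:265--275, 1988.

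\bibitem[Ou21]{Ou21}
W.~Ou.
\newblock Foliations whose first {C}hern class is nef.
\newblock arXiv:2105.10309, 2021.

\bibitem[Sim88]{Sim88}
C.~Simpson.
\newblock Constructing variations of {H}odge structure using {Y}ang--{M}ills theory and applications to uniformization.
\newblock {\em J. Amer. Math. Soc.}, 1:867--918, 1988.

\bibitem[Sim92]{Sim92}
C.~Simpson.
\newblock Higgs bundles and local systems.
\newblock {\em Publ. Math. IH\'ES}, 75:5--95, 1992.

\bibitem[SY97]{SY97}
H.~Shima and K.~Yagi.
\newblock Geometry of {H}essian manifolds.
\newblock {\em Differential Geom. Appl.}, 7:277--290, 1997.

\bibitem[Tak03]{Tak03}
S.~Takayama.
\newblock Local simple connectedness of resolutions of log-terminal singularities.
\newblock {\em Internat. J. Math.}, 14:825--836, 2003.

\bibitem[Tsu83]{Tsu83}
H.~Tsuchihashi.
\newblock Higher dimensional analogues of periodic continued fractions and cusp singularities.
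\newblock {\em T\^ohoku Math. J.}, 35:607--639, 1983.

\bibitem[Yeu09]{Yeu09}
S.-K. Yeung.
\newblock Geometry of domains with the uniform squeezing property.
\newblock {\em Adv. Math.}, 221:547--569, 2009.

\end{thebibliography}
\end{document}
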